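# Solving Bipartite Matching with $n^{4/9+o(1)}$ Streaming Passes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that computes an exact maximum weight matching of an $n$-vertex bipartite graph with polynomially bounded integer weights, using $\widetilde O(n)$ space and $n^{4/9+o(1)}$ passes over the edges. This takes exact bipartite matching below the $\sqrt n$ pass barrier. The best published bounds in this space were $n^{3/4+o(1)}$ passes for unweighted graphs and $\widetilde O(\sqrt m)$ passes for weighted graphs with $m$ edges.

Our main tool is a combinatorial method that resembles the weighted path finding of Lee and Sidford. It follows a path in the dual linear program while reweighting the edges, and in $\widetilde O(\sqrt{n/k})$ passes it either improves the dual solution or finds a cheap matching within $k$ edges of perfect. Consequently, if directed shortest paths take $\mathcal T$ passes then weighted bipartite matching takes $\widetilde O((n\mathcal T)^{1/3})$ passes. The stated bound follows from the recent shortest path algorithm of Hoppenworth, Li, Mahabadi and Tarnawski.

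## 1 Introduction

For a bipartite graph $G$ with edge set $E$ and weights $w\in\mathbb Z_{\ge0}^E$, the maximum weight matching problem is

$$\max_{M\subseteq E\text{ a matching}}\ \sum_{e\in M}w_e .\tag{1.1}$$

It is among the most studied problems in the *semi-streaming model* [7]. In this model the edges arrive in an arbitrary order, the algorithm has $\widetilde O(n)$ bits of memory, and the cost is the number of passes over the edges. Computation time is not charged.

For solving (1.1) exactly, $\sqrt n$ passes is a natural barrier. It is the number of phases of the Hopcroft–Karp algorithm [12]. It is also the number of iterations of the interior point method of Lee and Sidford [16], whose streaming implementation [4] uses $\widetilde O(n^{1.5})$ space. Until this year even directed reachability, a special case of (1.1), had no semi-streaming algorithm with polynomially fewer passes. Hoppenworth, Li, Mahabadi and Tarnawski [13] removed the barrier for reachability and shortest paths. This leaves the question of whether it can be removed for matching.

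In this paper we show that it can, even with weights. We solve (1.1) in $n^{4/9+o(1)}$ passes.

As in [16], we follow a path through the dual polytope while changing the weights of the constraints, so that the length of the path is governed by the number of variables and not by the number of constraints. We do this with cuts and partitions in place of Newton steps and Lewis weights. The resulting method needs little space, and it becomes faster when a few vertices may stay unmatched.

### 1.1 Previous Work

A direct implementation of the Hopcroft–Karp algorithm takes $O(n\log n)$ passes (see [2]). Liu, Song, Zhang, Zhang and Zhou [18] solved (1.1) in $\widetilde O(\sqrt m)$ passes with an interior point method. This is $\widetilde O(n)$ on dense graphs, and they raised the question of $o(n)$ passes.

Assadi, Jambulapati, Jin, Sidford and Tian [2] answered this question for unweighted graphs. They find a matching within $k$ of the maximum in $\widetilde O(n/k)$ passes and finish with $k$ reachability computations, for a total of $n^{3/4+o(1)}$ passes. Substituting [13] into their argument gives $n^{2/3+o(1)}$. However, that argument gives no bound below $\sqrt n$ even if reachability takes one pass.

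Van den Brand, Song and Weng [4] reached $\widetilde O(\sqrt n)$ passes for minimum cost flow by using more space. In the other direction, Guruswami and Onak [10] showed that $\Omega(\log n/\log\log n)$ passes are necessary.

| Year | Authors | Problem | Passes | Space |
|---|---|---|---|---|
| 1973 | Hopcroft and Karp [12] | unweighted | $O(n\log n)$ | $\widetilde O(n)$ |
| 2020 | Liu et al. [18] | weighted | $\widetilde O(\sqrt m)$ | $\widetilde O(n)$ |
| 2022 | Assadi et al. [2] | unweighted | $n^{3/4+o(1)}$ | $\widetilde O(n)$ |
| 2026 | van den Brand et al. [4] | weighted, optimal value | $\widetilde O(\sqrt n)$ | $\widetilde O(n^{1.5})$ |
| 2026 | [2] combined with [13] | unweighted | $n^{2/3+o(1)}$ | $\widetilde O(n)$ |
| | This paper | weighted | $n^{4/9+o(1)}$ | $\widetilde O(n)$ |

### 1.2 Our Results

Our main result is the following.

**Theorem 1 (Bipartite Matching).** *There is a randomized algorithm that, given a stream of the edges of an $n$-vertex bipartite graph with integer weights in $[0,\mathrm{poly}(n)]$, outputs a maximum weight matching with high probability in $\widetilde O(n)$ space and $n^{4/9+o(1)}$ passes.*

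We obtain it from a reduction to shortest paths.

**Theorem 2 (Reduction to Shortest Paths).** *Suppose that single-source distances in directed graphs with $O(n)$ vertices and positive integer lengths at most $\mathrm{poly}(n)$ can be computed with high probability in $\widetilde O(n)$ space and $\mathcal T$ passes. Then the problem of Theorem 1 can be solved with high probability in $\widetilde O(n)$ space and $\widetilde O((n\mathcal T)^{1/3})$ passes.*

Most of the work lies in the next theorem, which uses no shortest path algorithm. Potentials and their values are defined in Section 2.

**Theorem 3 (Path Finding).** *Let $G$ be a bipartite graph with $n$ vertices on each side and integer costs $c_e\in[0,\mathrm{poly}(n)]$, and let $k\in[n]$. In $O(n\log^4n)$ words of space and $O(\sqrt{n/k}\,\log^8n)$ passes we can compute, with high probability, one of the following:*

- *(a) a matching $M$ with $|M|>n-k$ and $c(M)\le33n$;*
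- *(b) an integer potential $\pi$ that satisfies every edge, with $\mathrm{val}(\pi)\ge n$ and $\|\pi\|_\infty=O(n)$.*

Apart from linear programming duality for matchings, we use one external result. It is needed only to pass from Theorem 2 to Theorem 1.

**Theorem 4 (Hoppenworth, Li, Mahabadi and Tarnawski [13]).** *Single-source distances in $n$-vertex directed graphs with positive, polynomially bounded integer lengths can be computed with high probability in $\widetilde O(n)$ space and $n^{1/3+o(1)}$ passes.*

A $(1+1/\mathrm{polylog}(n))$-approximate form of Theorem 4 would also suffice, by the reduction from exact to approximate distances of Rozhoň et al. [20].

Our algorithm performs an exhaustive search between passes. It stays within the space bound but takes exponential time. We do not know whether Theorem 1 holds with polynomial time, or whether the exponent $4/9$ can be lowered to $1/3$.

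### 1.3 Geometric Motivation

This subsection and the next are informal. Suppose all costs are zero and $G$ has a perfect matching $M^*$. Let $S$ be the set of edges stored so far. If $S$ has no matching of size greater than $n-k$, then by König's theorem there is a $0/1$ potential, or *cut*, that satisfies $S$ and has value at least $k$. On $M^*$, the number of edges this cut violates exceeds the number it leaves slack by at least $k$.

The classical response is to double the sampling probability of each violated edge [5, 1]. An edge is stored after $O(\log n)$ doublings, so at most $\widetilde O(n/k)$ cuts can be used. At one cut per pass this takes $\widetilde O(n/k)$ passes.

Now view the running sum of the cuts as a path in the dual. An interior point method would advance along this path as far as it can while every slack changes by a small relative amount. In the same way, we may use many cuts in one pass, provided that no edge is violated by much more than the earlier cuts have separated its endpoints.

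We cannot check this condition on edges that we have not stored, so we check it on all pairs of vertices. We maintain partitions of the vertices and refine them by randomly chosen cuts. Two vertices stay in one cluster as long as few cuts have separated them. When a cluster splits, we say that the vertices on its smaller side *move*. Each vertex moves $O(\log n)$ times per partition, so there are $\widetilde O(n)$ moves in total.

A pass must end when every available cut would move about $k$ vertices that have already moved in that pass. Suppose this happens in $\tau$ passes, and consider a cut that is still available in the last of them. It was available in all the earlier ones too, so from the start it would have moved about $\tau k$ vertices. We therefore use such *wide* cuts first. They exhaust the supply of moves within $\widetilde O(n/(\tau k))$ passes. Balancing the two counts gives $\tau=\sqrt{n/k}$.

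### 1.4 Path Finding

Our method resembles the scheme in [16] in three ways.

- The point and the weights are maintained separately, and the weights follow the point multiplicatively.
- The weights have total size $\widetilde O(n)$. For us they are sampling probabilities, so their size is the space that we use.
- A step is controlled in two ways at once, by an $\ell_\infty$ condition and by a weighted total. These play the role of the two parts of the mixed norm in [16].

We use no theorem from [16], and several ingredients have earlier sources. Reweighting violated constraints and solving on a sample is due to Clarkson [5], and Assadi [1] applied it to streaming matching. Our space bound is a sample compression argument in the manner of Littlestone and Warmuth [17]. Charging a split to its smaller side is due to Hopcroft [11]. Refining a partition by reachability cuts appears in the parallel algorithms of Fineman [8] and of Jambulapati, Liu and Sidford [14].

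Stopping a continuous method early and finishing with augmenting paths follows [19, 6, 3, 2]. Our $\sqrt{n/k}$ trade-off is the counterpart of the $\sqrt{m/k}$ trade-off behind the unit capacity flow algorithm of Kathuria, Liu and Sidford [15]. The outer loop is cost scaling in the style of Gabow and Tarjan [9].

### 1.5 Paper Organization

Section 2 fixes notation. Section 3 describes the path finding algorithm and Section 4 analyzes it. Section 5 proves Theorems 1, 2 and 3. A standard martingale inequality is proved in Appendix A.

## 2 Notation

**Graphs.** From here on $G=(L\cup R,E)$ is a simple bipartite graph with $|L|=|R|=n$, and $V=L\cup R$. When we write an edge as $uv$ we mean $u\in L$ and $v\in R$. Costs $c_e$ are nonnegative integers, and $c(M)=\sum_{e\in M}c_e$.

**Potentials.** A *potential* is a vector $x\in\mathbb R^V$. It *satisfies* the edge $e=uv$ if $x_v-x_u\le c_e$, and it *violates* $e$ otherwise. Its *value* and its *reduced costs* are

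$$\mathrm{val}(x)=\sum_{v\in R}x_v-\sum_{u\in L}x_u,\qquad c^x_{uv}=c_{uv}+x_u-x_v .$$

Every perfect matching $M$ has $c^x(M)=c(M)-\mathrm{val}(x)$.

**Misc.** We write $[t]=\{1,\dots,t\}$ and $t_+=\max\{t,0\}$. A word has $O(\log n)$ bits, and $\widetilde O$ hides factors polylogarithmic in $n$. "With high probability" means with probability $1-n^{-C}$ for any fixed constant $C$.

## 3 Weighted Path Finding

Here we describe the algorithm behind Theorem 3. We define the directions in which it may step (Section 3.1), the measure of a step (Section 3.2) and the weights (Section 3.3). We then state the algorithm (Section 3.4).

### 3.1 Preliminaries

Fix $k\in[n]$. We use the parameters

$$\lambda=\lceil\log_2(2n)\rceil,\qquad \ell=\lceil32n/k\rceil,\qquad \beta=\sqrt{nk},\qquad r=3072\lambda,$$

$$N=\lceil6nr/k\rceil,\qquad I=\lceil\log_2(8N)\rceil,\qquad H=rI .$$

Note that $32n\le k\ell\le33n$, $I=O(\lambda)$ and $H=O(\lambda^2)$.

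**Definition 5 (Candidates).** For $S\subseteq E$, let $\mathcal C(S)$ be the set of $x\in\{0,1,\dots,\ell\}^V$ that satisfy every edge of $S$ and have $\mathrm{val}(x)\ge k\ell$.

The set $\mathcal C(S)$ can only shrink as $S$ grows.

**Lemma 6.** *If $\mathcal C(S)=\emptyset$, then $S$ contains a matching $M$ with $|M|>n-k$ and $c(M)\le33n$.*

*Proof.* Apply Egerváry's theorem [21, Theorem 17.1] to the edges of $S$ with $c_e<\ell$, with weights $\ell-c_e$. It gives a matching $M$ and an integer vector $y\ge0$ such that $y_u+y_v\ge\ell-c_{uv}$ for all $uv\in S$ and $\sum_zy_z=\ell|M|-c(M)$. Every entry of $y$ is at most $\ell$, since $y$ has minimum sum.

Put $x_u=y_u$ on $L$ and $x_v=\ell-y_v$ on $R$. Then $x$ satisfies $S$, and $\mathrm{val}(x)=c(M)+\ell(n-|M|)$. Since $x\notin\mathcal C(S)$, this value is less than $k\ell\le33n$. ∎

### 3.2 Measuring Steps

Let $x\in\{0,\dots,\ell\}^V$, and let $\xi\in[\ell]$ be a *threshold*. A vertex $z$ is *low* if $x_z<\xi$ and *high* otherwise. Random thresholds are always uniform on $[\ell]$. Thus two vertices $u,v$ lie on different sides with probability $|x_u-x_v|/\ell$.

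**Definition 7 (Minority and Width).** Let $\mathcal P$ be a partition of $V$ into *clusters*. In each cluster, compare the set of low vertices with the set of high vertices and take the smaller one, choosing the low set in a tie. The union of these sets is the *minority* $\mathrm{Min}(\mathcal P,x,\xi)$. The *width* of $x$ is

$$\mathrm{wid}(\mathcal P,x)=\mathbb E_\xi\,|\mathrm{Min}(\mathcal P,x,\xi)| .$$

To *refine* $\mathcal P$ by $(x,\xi)$ is to split each cluster into its low and high parts. The vertices of $\mathrm{Min}(\mathcal P,x,\xi)$ are said to *move* in this refinement.

**Lemma 8 (Refinement).** *Let $\mathcal Q_0,\mathcal Q_1,\dots$ be partitions of $V$, each obtained from the previous one by a refinement.*

1. *Each vertex moves at most $\lambda$ times.*
2. *For fixed $x$, the width $\mathrm{wid}(\mathcal Q_t,x)$ is nonincreasing in $t$.*
3. *For fixed $x$ and $\xi$, we have $\left|\bigcup_t\mathrm{Min}(\mathcal Q_t,x,\xi)\right|\le2\,|\mathrm{Min}(\mathcal Q_0,x,\xi)|$.*

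*Proof.* When a vertex moves, the size of its cluster at least halves. This gives the first claim. The second follows from $\sum_i\min\{a_i,b_i\}\le\min\{\sum_ia_i,\sum_ib_i\}$.

For the third, let $A=\mathrm{Min}(\mathcal Q_0,x,\xi)$. Any cluster $C$ of any $\mathcal Q_t$ lies inside a cluster of $\mathcal Q_0$, so its two sides are $C\cap A$ and $C\setminus A$. If a vertex of $C\setminus A$ is in the minority of $C$, then $|C\setminus A|\le|C\cap A|$. The clusters with this property form a laminar family, so its maximal members are disjoint. Together they contain at most $|A|$ vertices outside $A$. ∎

The algorithm maintains partitions $\mathcal P_1,\dots,\mathcal P_H$. Partition $\mathcal P_h$ has *scale* $\lceil h/r\rceil$, so there are $r$ partitions of each scale $i\in[I]$. A *random index* $a$ is distributed as

$$\Pr[a=h]=p_h=\frac{2^{-\lceil h/r\rceil}}{r}\quad\text{for }h\in[H],\qquad\Pr[a=0]=2^{-I}.$$

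The partitions of scale $i$ have total probability $2^{-i}$. Summing over the scales gives

$$\Pr[a\ge s]\le2r\,p_s\qquad\text{for all }s\in[H].\tag{3.1}$$

### 3.3 The Weight Function

The algorithm runs in *rounds*. A round consists of one pass followed by a sequence of *steps*. In a step the algorithm chooses a potential $x$ and draws a threshold $\xi$ and an index $a$. If $a\ne0$, it refines $\mathcal P_a$ by $(x,\xi)$.

For each vertex $z$ that moves, the algorithm records the round number, the step number, $a$, $\xi$, $z$ and $x_z$. The list of these records is the *transcript*.

**Definition 9 (Strikes and Weights).** A step *strikes* the edge $e=uv$ if it separates $u$ from $v$ in $\mathcal P_a$, where they shared a cluster before the step, and one of the following holds:

- $u$ moves and $x_u<\xi-c_e$;
- $v$ moves and $x_v\ge\xi+c_e$.

The *weight* of $e$ is $g_e=2^{b_e-2\lambda}$, where $b_e$ is the number of completed rounds in which $e$ was struck.

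Two vertices of one cluster are separated exactly when one of them moves and the other does not. Hence the transcript determines the partitions. Together with the endpoints and the cost of $e$, it also determines $g_e$.

Let $U_e$, for $e\in E$, be independent and uniform on $[0,1]$. In every round the stored set is

$$S=\{e\in E:U_e\le g_e\}.$$

This set only grows. The numbers $U_e$ are needed only in the analysis. In the first pass we store each edge with probability $2^{-2\lambda}$. In a later pass, an edge that is not yet stored and whose weight has just doubled to $g_e$ is stored with probability $g_e/(2-g_e)$. This produces the same distribution.

**Lemma 10.** *Suppose every step uses a potential that satisfies $S$. Then an edge is struck only while it is outside $S$, and each edge is struck in at most $2\lambda$ rounds.*

*Proof.* In the first case of Definition 9, $u$ is low, so $v$ is high and $x_v\ge\xi>x_u+c_e$. In the second case, $v$ is high, so $u$ is low and $x_v\ge\xi+c_e>x_u+c_e$. In both cases $x$ violates $e$, so $e\notin S$. After $2\lambda$ rounds with a strike we have $g_e=1$, and $e$ belongs to $S$ from then on. ∎

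### 3.4 The Algorithm

The algorithm passes through *stages* $s=1,\dots,H+1$. In stage $s\le H$ it uses only candidates that are wide for $\mathcal P_s$. Within a round, $Z$ denotes the set of vertices that have moved so far in that round. The *exempt set* of $(x,\xi)$ is

$$\mathrm{Ex}(x,\xi)=Z\cap\bigcup_{h<s}\mathrm{Min}(\mathcal P_h,x,\xi).$$

These are the vertices that could move for a second time. We permit a few of them, and we pay for them by adjusting their potentials at the end.

> **Algorithm 1:** $\texttt{pathFinding}(G,c,k)$
>
> Set $\mathcal P_h=\{V\}$ for all $h\in[H]$. Set $s=1$ and $X=Y=0\in\mathbb Z^V$. Repeat the following round.
>
> 1. Make one pass and update $S$.
> 2. If $\mathcal C(S)=\emptyset$, return a matching as in Lemma 6.
> 3. While $s\le H$ and every $x\in\mathcal C(S)$ has $\mathrm{wid}(\mathcal P_s,x)\le\beta$, increase $s$ by one.
> 4. If $s\le H$, let $\mathcal F=\{x\in\mathcal C(S):\mathrm{wid}(\mathcal P_s,x)>\beta\}$. Otherwise let $\mathcal F=\mathcal C(S)$.
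> 5. Set $Z=\emptyset$ and repeat the following.
>    - (i) If every $x\in\mathcal F$ has $\mathbb E_\xi|\mathrm{Ex}(x,\xi)|>k/4$, end the round and call it *blocked*.
>    - (ii) Begin a step. Choose $x\in\mathcal F$ with $\mathbb E_\xi|\mathrm{Ex}(x,\xi)|\le k/4$. For $z\in V$ let $y_z=|\{\xi\in[\ell]:z\in\mathrm{Ex}(x,\xi)\}|$. Add $x$ to $X$ and $y$ to $Y$.
>    - (iii) Draw $\xi$ and $a$ independently. If $a\ne0$, refine $\mathcal P_a$ by $(x,\xi)$, record the moves, and add the vertices that moved to $Z$.
>    - (iv) If this was the $N$-th step overall, return the potential $\pi$ defined in (3.2).
>    - (v) If $a\ge s$, end the round and call it *advancing*.

The potential returned in (iv) is

$$\pi_u=\left\lceil\frac{X_u+\frac32Y_u+\frac32\ell r}{3N}\right\rceil\ \ (u\in L),\qquad\pi_v=\left\lfloor\frac{X_v-\frac32Y_v}{3N}\right\rfloor\ \ (v\in R).\tag{3.2}$$

Line 5 begins with $\mathcal F\ne\emptyset$ and $Z=\emptyset$. So every round either returns in line 2 or performs a step, and the algorithm terminates. The partition $\mathcal P_s$ can change only in the last step of a round.

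The sets $\mathcal C(S)$ and $\mathcal F$ are never stored. We search them by enumerating $\{0,\dots,\ell\}^V$, which takes $O(n)$ words.

## 4 Analysis of the Path

We bound the space in Section 4.1 and the number of rounds in Section 4.2. In Section 4.3 we show that the potential (3.2) is feasible and has large value.

### 4.1 Size of the Weights

**Lemma 11.** *The transcript always has $O(n\lambda^3)$ records. With probability at least $0.99$, we have $|S|=O(n\lambda^4)$ in every round.*

*Proof.* By Lemma 8 there are at most $2nH\lambda=O(n\lambda^3)$ moves. Each record has $O(\lambda)$ bits. So the number of possible transcripts is $K\le2^{O(n\lambda^4)}$.

Fix a transcript $\tau$ that can occur at the start of a round. It determines the weights $g_e\le1$ and the set $E_\tau$ of edges struck so far. Let $S_\tau=\{e:U_e\le g_e\}$. Let $\mathcal E_\tau$ be the event that $U_e>g_e/2$ for all $e\in E_\tau$.

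If the algorithm does produce $\tau$, then $\mathcal E_\tau$ holds. Indeed, in the last round in which $e\in E_\tau$ was struck, its weight was $g_e/2$, and it was outside $S$ by Lemma 10. In that case the next pass stores exactly $S_\tau$.

Since $\tau$ is fixed and the $U_e$ are independent,

$$\mathbb E\left[\mathbf 1_{\mathcal E_\tau}\,2^{|S_\tau|}\right]=\prod_{e\in E_\tau}\left((1-g_e)+2\cdot\frac{g_e}2\right)\prod_{e\notin E_\tau}\left(1+2^{-2\lambda}\right)\le\left(1+2^{-2\lambda}\right)^{n^2}\le2 .$$

By Markov's inequality, the probability that $\mathcal E_\tau$ holds and $2^{|S_\tau|}\ge200K$ is at most $1/(100K)$. A union bound over $\tau$ completes the proof. ∎

### 4.2 Counting Rounds

The main result of this subsection is the following.

**Lemma 12.** *The expected number of rounds is $O(\lambda^7\sqrt{n/k})$.*

We count advancing rounds and blocked rounds separately.

**Lemma 13 (Advancing Rounds).** *The expected number of advancing rounds is at most $4nHr\lambda/\beta$.*

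*Proof.* Stage $H+1$ has no advancing rounds. Consider a step in a stage $s\le H$, and condition on everything before the draw of $\xi$ and $a$. By (3.1), the step ends the round as advancing with probability at most $2rp_s$. The expected number of vertices that move in $\mathcal P_s$ is $p_s\,\mathrm{wid}(\mathcal P_s,x)>p_s\beta$.

Summing over the steps, the expected number of advancing rounds is at most $2r/\beta$ times the expected number of moves. There are at most $2nH\lambda$ moves. ∎

**Lemma 14 (Blocked Rounds).** *Each stage has at most $8H^2\lambda\beta/k$ blocked rounds.*

*Proof.* Fix a stage $s$ that has a blocked round. Let $x^\circ$ be any member of $\mathcal F$ in the last blocked round of this stage. The set $S$ only grows and widths only decrease. Hence $x^\circ$ belongs to $\mathcal F$ in every earlier round of the stage, and it has been a candidate since the algorithm began.

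For each $h<s$, the algorithm left stage $h$ because every candidate had width at most $\beta$ for $\mathcal P_h$. So $\mathrm{wid}(\mathcal P_h,x^\circ)\le\beta$ at the start of stage $s$.

Let $A(\xi)$ be the set of vertices that lie in $\mathrm{Min}(\mathcal P_h,x^\circ,\xi)$ for some $h<s$ at some moment of stage $s$. Part 3 of Lemma 8 gives

$$\mathbb E_\xi|A(\xi)|\le2H\beta .$$

Let $Z_1,\dots,Z_B$ be the final sets $Z$ of the blocked rounds of the stage. At the end of the $j$-th of these rounds, the test in line 5(i) applied to $x^\circ$, and $\mathrm{Ex}(x^\circ,\xi)\subseteq Z_j\cap A(\xi)$. Therefore $\mathbb E_\xi|Z_j\cap A(\xi)|>k/4$.

A vertex moves at most $H\lambda$ times in all, so it lies in at most $H\lambda$ of the sets $Z_j$. Hence

$$\frac{Bk}4\le\mathbb E_\xi\sum_{j\in[B]}|Z_j\cap A(\xi)|\le H\lambda\cdot2H\beta .\qquad∎$$

*Proof of Lemma 12.* Every round except the last is advancing or blocked. There are $H+1$ stages, and $n/\beta=\beta/k=\sqrt{n/k}$. Now apply Lemmas 13 and 14 with $H=O(\lambda^2)$ and $r=O(\lambda)$. ∎

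### 4.3 Feasibility of the Path

The main result of this subsection is the following.

**Lemma 15.** *With probability at least $0.99$ the following holds. If the algorithm returns a potential $\pi$, then $\pi$ satisfies every edge of $G$, $\mathrm{val}(\pi)\ge n$ and $\|\pi\|_\infty\le\ell+1$.*

To prove it we compare, for each edge, how much the path violates the edge with how much it separates the endpoints. Let $x^{(t)}$ and $y^{(t)}$ be the vectors chosen in step $t$. For an edge $e=uv$ define

$$\delta_t=x_v^{(t)}-x_u^{(t)},\qquad\Xi_t=\left\{\xi\in[\ell]:\ x_u^{(t)}+c_e<\xi\le x_v^{(t)}-c_e\ \text{ and }\ u,v\notin\mathrm{Ex}(x^{(t)},\xi)\right\}.$$

The exempt sets here are those of line 5(ii), so $\Xi_t$ is determined before the draws of step $t$. The definitions give

$$(\delta_t)_+\le|\Xi_t|+2c_e+y_u^{(t)}+y_v^{(t)}.\tag{4.1}$$

Call step $t$ a *hit* on $e$ if the threshold drawn lies in $\Xi_t$, the index $a$ is nonzero, and $u,v$ share a cluster of $\mathcal P_a$ before the step.

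**Lemma 16.** *Each edge is hit at most $6\lambda$ times.*

*Proof.* A hit separates $u$ from $v$, so exactly one of them moves. Both inequalities of Definition 9 hold when $\xi\in\Xi_t$, so a hit is a strike. By Lemma 10 it suffices to show that a round contains at most three hits on $e$.

At most one step of a round has $a\ge s$. Consider a hit with $1\le a<s$. The endpoint that moves lies in $\mathrm{Min}(\mathcal P_a,x^{(t)},\xi)$ and is not exempt. So it was outside $Z$ before the step, and it is in $Z$ afterwards. This happens at most once per round for each of the two endpoints. ∎

**Lemma 17 (Relative Violation).** *With probability at least $0.99$, every edge satisfies*

$$\sum_t|\Xi_t|\le\frac13\sum_t|\delta_t|+\ell r .$$

*Proof.* Fix $e=uv$. Write $D=\frac1\ell\sum_t|\delta_t|$ and $Q=\frac1\ell\sum_t|\Xi_t|$.

Fix a scale $i\in[I]$. Let $n_t$ be the number of partitions of scale $i$ in which $u$ and $v$ are separated after $t$ steps. Let $n_*$ be its final value. Conditioned on everything before the draws of step $t$:

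- $n_t=n_{t-1}+1$ with probability at most $2^{-i}|\delta_t|/\ell$, and otherwise $n_t=n_{t-1}$;
- step $t$ is a hit on $e$ with an index of scale $i$ with probability exactly $2^{-i}\left(1-\frac{n_{t-1}}r\right)\frac{|\Xi_t|}\ell$.

Apply Lemma 19 to these two sequences with $b=10\lambda$, and bound the number of hits by Lemma 16. Except with probability $2e^{-10\lambda}$,

$$n_*\le2^{1-i}D+10\lambda\qquad\text{and}\qquad2^{-i}\left(1-\frac{n_*}r\right)Q\le2\cdot6\lambda+20\lambda=32\lambda .\tag{4.2}$$

There are at most $n^2I$ pairs $(e,i)$. So with probability at least $0.99$, (4.2) holds for all of them. Assume that it does.

Let $i\ge1$ be the least integer with $2^ir\ge8D$. Since $D\le N$, we have $i\le I$. The first inequality of (4.2) gives $n_*\le r/4+10\lambda\le r/2$. The second then gives

$$Q\le2^i\cdot64\lambda=\frac{2^ir}{48}.$$

By the choice of $i$ we have $2^ir\le\max\{2r,16D\}$. Hence $Q\le D/3+r$. ∎

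*Proof of Lemma 15.* Assume the conclusion of Lemma 17, and suppose that all $N$ steps were performed. Fix $e=uv$. Let $P=\sum_t(\delta_t)_+$ and $P'=\sum_t(-\delta_t)_+$. Summing (4.1) and applying Lemma 17 gives

$$P\le\tfrac13(P+P')+\ell r+2Nc_e+Y_u+Y_v .$$

Rearranging,

$$X_v-X_u=P-P'\le P-\tfrac12P'\le3Nc_e+\tfrac32(\ell r+Y_u+Y_v).$$

By (3.2), this implies $\pi_v-\pi_u\le c_e$.

Each $x^{(t)}$ has value at least $k\ell$, and each $y^{(t)}$ has entry sum at most $k\ell/4$. Since $N\ge6nr/k$, we have $\frac32n\ell r\le\frac14k\ell N$. Rounding in (3.2) loses at most $2n$. Therefore

$$\mathrm{val}(\pi)\ge\frac{k\ell N\left(1-\frac38-\frac14\right)}{3N}-2n=\frac{k\ell}8-2n\ge2n .$$

Finally, the entries of $X$ and $Y$ lie in $[0,\ell N]$, and $r\le N/6$. Thus $\|\pi\|_\infty\le\ell+1$. ∎

## 5 Efficient Algorithms

Here we prove the main theorems. Section 5.1 proves Theorem 3. Section 5.2 shows how to complete a nearly perfect matching. Section 5.3 combines the two to prove Theorems 2 and 1.

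### 5.1 Path Finding Algorithm

*Proof of Theorem 3.* Run Algorithm 1. Abort it if $|S|$ exceeds the bound of Lemma 11, or if the number of rounds exceeds ten times the bound of Lemma 12. If it returns a potential, check with one more pass that the potential satisfies every edge.

By Lemmas 6, 11, 12 and 15 and Markov's inequality, a run produces a valid outcome (a) or (b) with probability at least $0.88$. So $O(\log n)$ successive runs suffice with high probability. Each round takes one pass. The memory holds $S$, the transcript, the partitions and $O(1)$ vectors indexed by $V$, which is $O(n\log^4n)$ words. ∎

### 5.2 Completing a Matching

Suppose that $G$ has a perfect matching. For a potential $p$, let $\mathrm{gap}(p)$ be the minimum of $c^p(M)$ over perfect matchings $M$. If $p$ satisfies every edge then $\mathrm{gap}(p)\ge0$. For any potential $q$,

$$\mathrm{gap}(p+q)=\mathrm{gap}(p)-\mathrm{val}(q).$$

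The next lemma is the successive shortest path method, run in a stream.

**Lemma 18.** *Assume the hypothesis of Theorem 2. Let $p$ be a polynomially bounded integer potential that satisfies every edge, and let $M$ be a matching with $|M|>n-k$. In $\widetilde O(n)$ space and $(k-1)(\mathcal T+1)$ passes we can find, with high probability, a perfect matching $M'$ and an integer potential $p'$ such that*

- *$p'$ satisfies every edge,*
- *$c^{p'}(M')\le c^p(M)$, and*
- *$\|p'-p\|_\infty\le n\cdot\mathrm{gap}(p)$.*

*Proof.* Let $\bar c_e=0$ for $e\in M$, and $\bar c_e=c_e^p$ otherwise. We maintain a matching $M'$ and a potential $q$ such that $\bar c^{\,q}\ge0$, with equality on $M'$, and $\mathrm{val}(q)\ge0$. Initially $M'=M$ and $q=0$.

While $M'$ is not perfect, form the residual graph. It has:

- an arc $u\to v$ of length $\bar c^{\,q}_{uv}$ for each $uv\notin M'$;
- an arc $v\to u$ of length $0$ for each $uv\in M'$;
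- an arc of length $0$ from a new source to each unmatched vertex of $L$.

Its arcs can be generated from the edge stream and $O(n)$ stored words.

Replace each length $d$ by $(2n+2)d+1$, and compute distances from the source in $\mathcal T$ passes. A simple path has at most $2n$ arcs. So shortest paths for the new lengths are shortest for the old ones, and the old distances $d(z)$ are recovered by integer division. In one more pass, record for each reachable vertex an incoming arc that is tight for the new distances. The new lengths are positive, so these arcs form a shortest path tree.

Let $d^*$ be the distance to the nearest unmatched vertex of $R$. For every perfect matching $M^*$, the symmetric difference of $M^*$ and $M'$ contains an augmenting path. Hence $d^*\le\min_{M^*}\bar c^{\,q}(M^*)\le\mathrm{gap}(p)$.

Add $\min\{d(z),d^*\}$ to each $q_z$, and augment $M'$ along the tree path to that nearest vertex. We check the invariants.

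- Reduced costs stay nonnegative by the triangle inequality, and they become zero along the path.
- The endpoints of a matched edge have equal distances, so that edge keeps reduced cost zero.
- Matched pairs and unmatched vertices of $L$ contribute zero to the change in $\mathrm{val}(q)$, so $\mathrm{val}(q)$ does not decrease.

After at most $k-1$ augmentations $M'$ is perfect. Let $p'=p+q$. Then $c^{p'}-\bar c^{\,q}=c^p-\bar c$, which equals $c^p$ on $M$ and is zero elsewhere. Hence $c^{p'}\ge0$, and $c^{p'}(M')=c^p(M\cap M')\le c^p(M)$. Each augmentation changes an entry of $q$ by at most $\mathrm{gap}(p)$. ∎

### 5.3 Maximum Weight Matching

*Proof of Theorem 2.* We first reduce to minimum cost perfect matching. Let $W\ge1$ bound the weights. Take two copies of the input graph, with the sides of the second copy exchanged. Give both copies of an edge $e$ the cost $W-w_e$. Join each vertex to its own copy by an edge of cost $W$.

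The new graph has $n$ vertices on each side and has a perfect matching. A perfect matching that restricts to $M_1$ and $M_2$ on the two copies costs $nW-w(M_1)-w(M_2)$. Any matching of the input can be used in both copies. So in a minimum cost perfect matching, $M_1$ has maximum weight.

Multiply all costs by $64n$ and call the result $c$. Let $k=\lceil(n/\mathcal T^2)^{1/3}\rceil$. Start with $p=0$, and let $\Delta$ be the least power of two that is at least $nW$. We maintain the invariant

$$p\text{ is an integer potential that satisfies every edge, and }\ \mathrm{gap}(p)\le68n\Delta .\tag{5.1}$$

It holds initially, since $\mathrm{gap}(0)\le64n^2W$. Now repeatedly apply Theorem 3 to the costs $\hat c_e=\lfloor c_e^p/\Delta\rfloor$, which can be computed as the edges arrive.

*Outcome (b).* Replace $p$ by $p+\Delta\pi$. Since $c^p\ge\Delta\hat c$ and $\pi$ satisfies every edge for the costs $\hat c$, the new $p$ satisfies every edge. The gap decreases by $\Delta\,\mathrm{val}(\pi)\ge n\Delta$. By (5.1), this happens at most $68$ times for each value of $\Delta$.

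*Outcome (a).* The matching $M$ has $c^p(M)\le\Delta(\hat c(M)+n)\le34n\Delta$. Apply Lemma 18, and replace $p$ by $p'$. We obtain a perfect matching $M'$ with $c^p(M')\le34n\Delta$. If $\Delta>1$, halve $\Delta$, and (5.1) still holds. If $\Delta=1$, stop and output $M'$.

At termination, every perfect matching $M^*$ satisfies

$$c(M')-c(M^*)=c^p(M')-c^p(M^*)\le34n .$$

All costs are multiples of $64n$, so $M'$ is optimal.

There are $O(\log(nW))$ values of $\Delta$. The bounds in Theorem 3 and Lemma 18 keep $p$ polynomially bounded. Each call succeeds with high probability, and so all of them do. The space is $\widetilde O(n)$, and the number of passes is

$$\widetilde O\left(\sqrt{n/k}+(k-1)\mathcal T\right)=\widetilde O\left((n\mathcal T)^{1/3}\right).\qquad∎$$

*Proof of Theorem 1.* Apply Theorem 2 with $\mathcal T=n^{1/3+o(1)}$, which Theorem 4 provides. ∎

## A Martingale Inequality

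**Lemma 19.** *Let $J_1,\dots,J_N$ be $\{0,1\}$-valued random variables adapted to a filtration. Let $\mu_t$ be the conditional expectation of $J_t$ given the past. For every $b>0$, each of the inequalities*

$$\sum_tJ_t\le2\sum_t\mu_t+b,\qquad\sum_t\mu_t\le2\sum_tJ_t+2b$$

*fails with probability at most $e^{-b}$.*

*Proof.* For real $\eta$, the conditional expectation of $e^{\eta J_t}$ is $1+(e^\eta-1)\mu_t\le\exp((e^\eta-1)\mu_t)$. Hence

$$\mathbb E\exp\left(\eta\sum_tJ_t-(e^\eta-1)\sum_t\mu_t\right)\le1 .$$

Apply Markov's inequality with $\eta=1$ and with $\eta=-1$, and use $e-1\le2$ and $1-e^{-1}\ge\frac12$. ∎

When we apply this lemma to a run that stops before step $N$, we set $J_t=\mu_t=0$ for the remaining steps.
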